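\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\uhr}{\upharpoonright}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\tleq}{\leq_{\mathrm T}}
\newcommand{\teq}{\equiv_{\mathrm T}}
\newcommand{\cat}{{}^\frown}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\wt}{wt}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{q}[thm]{Question}

\title[A Minimal $\omega$-Model of RT$^2_2$]{A Minimal $\omega$-Model of
Ramsey's Theorem for Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Ramsey's Theorem for pairs has a minimal $\omega$-model. No
proper $\omega$-submodel of our model satisfies even the principle 2-DNR. The
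model can be chosen so that each of its diagonally noncomputable functions
computes a given incomplete c.e.\ set, so Seetapun's cone avoidance theorem can
fail inside a model of RT$^2_2$. Moreover, the model contains no infinite set
on which Kolmogorov complexity is bounded below by a computable order. This
strengthens Liu's theorems that RT$^2_2$ implies neither WKL$_0$ nor WWKL$_0$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent This paper is about the $\omega$-models of Ramsey's Theorem for
pairs. Many theorems describe what such a model can leave out. We show that
there is one from which nothing more can be left out.

Recall that RT$^2_2$ asserts that for every $f:[\omega]^2\to 2$ there is an
infinite set $H$ that is \emph{homogeneous}, meaning that $f$ is constant on
$[H]^2$. Its restriction to \emph{stable} colorings, those for which
$\lim_y f(\{x,y\})$ always exists, is SRT$^2_2$. Over the base theory RCA$_0$,
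which we always assume, RT$^2_2$ is the conjunction of SRT$^2_2$ and the
cohesiveness principle COH \cite{CJS}. A function $p$ is \emph{diagonally
noncomputable relative to $Y$} if $p(e)\neq\Phi^Y_e(e)$ for all $e$. The
principle DNR says that there is such a function for each set $Y$, and 2-DNR
says that there is one relative to $Y'$ for each set $Y$. We identify an
$\omega$-model with its second-order part, which is a Turing ideal. An
$\omega$-model of a theory is \emph{minimal} if none of its proper subsets is an
$\omega$-model of that theory. Simpson \cite{Si} is our reference for reverse
mathematics.

Seetapun \cite{SS} proved that any given noncomputable set is omitted by some
$\omega$-model of RT$^2_2$. Hirschfeldt, Jockusch, Kjos-Hanssen, Lempp, and
Slaman \cite[Theorem 4.5]{HJKLS} showed that, for computable stable colorings,
cone avoidance can be carried out within the $\Delta^0_2$ sets. They also gave
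a lower bound, by proving that SRT$^2_2$ implies DNR. J. Miller showed that
2-DNR is equivalent to the Rainbow Ramsey Theorem for pairs, and hence follows
from RT$^2_2$ (see \cite{Pa}). The two main problems discussed in \cite{HJKLS}
have since been solved. Liu \cite{Liu1,Liu2} showed that RT$^2_2$ has an
$\omega$-model containing no PA degree, and even one containing no set of
positive effective Hausdorff dimension. Chong, Slaman, and Yang \cite{CSY}
separated SRT$^2_2$ from RT$^2_2$, and Monin and Patey \cite{MP1} did so with an
$\omega$-model.

For each of the five standard systems of reverse mathematics, the existence of
minimal $\omega$-models is settled in \cite[Chapter VIII]{Si}. The systems
RCA$_0$ and ACA$_0$ have least $\omega$-models, while WKL$_0$, ATR$_0$, and
$\Pi^1_1$-CA$_0$ have no minimal ones. Cai, Greenberg, and McInerney \cite{CGM}
built an initial segment of the Turing degrees of order type $\omega$ in which
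each degree is diagonally noncomputable relative to the previous one. This
segment yields a minimal $\omega$-model of DNR. As far as we know, the
corresponding problem for RT$^2_2$ has remained unsettled.

Seetapun's theorem shows that RT$^2_2$ has no least $\omega$-model, and suggests
a way to show that it has no minimal one: given a model, pick a noncomputable
member and avoid its upper cone. The difficulty is that the cone avoiding
solutions need not lie in the given model. Our main theorem shows that this
difficulty cannot be overcome. In its statement, an \emph{order} is a
nondecreasing unbounded function from $\omega$ to $\omega$, and $K$ is
prefix-free Kolmogorov complexity. We say that $g$ \emph{dominates} $f$ if
$g(n)>f(n)$ for almost all $n$.

\begin{thm}\label{main}
Let $C$ be a c.e.\ set that is not Turing complete. There is an $\omega$-model
$\mc M$ of RT$^2_2$, containing $C$ and consisting of arithmetic sets, with the
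following properties.
\begin{enumerate}
\item No proper subset of $\mc M$ is an $\omega$-model of 2-DNR. In
particular, $\mc M$ is a minimal $\omega$-model of RT$^2_2$.
\item Every diagonally noncomputable function in $\mc M$ computes $C$.
\item If $p\in\mc M$ is diagonally noncomputable, then
$n\mapsto\max_{e\leq n}p(e)$ dominates every computable function.
\item If $h$ is a computable order, then every infinite set in $\mc M$ has an
element $x$ with $K(x)<h(x)$.
\end{enumerate}
\end{thm}

By (1), the single model $\mc M$ is minimal for every theory between 2-DNR and
RT$^2_2$. Part (2) shows that cone avoidance is not a consequence of RT$^2_2$,
even for computable stable colorings (Corollary \ref{seetapun}).

Parts (3) and (4) limit the implication from SRT$^2_2$ to DNR found in
\cite{HJKLS}. It follows from \cite{Liu2} that RT$^2_2$ need not supply a
diagonally noncomputable function with a computable bound. By (3), it need not
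supply one whose initial segments obey a computable bound even infinitely
often. Similarly, \cite{Liu2} gives a model in which no set has initial
segments that are all complex, whereas (4) rules out every infinite collection
of complex strings, whether or not they lie along a single path. Our proof does
not use Liu's theorems or his combinatorics.

We build $\mc M$ from a chain $Z_0\tleq Z_1\tleq\cdots$ in which each set is
forced into every submodel containing the previous one. There are three
ingredients. First, $Z_{n+1}$ has a \emph{modulus} $m$ over $Z_n$: every
function that dominates $m$ computes $Z_{n+1}$ when joined with $Z_n$. Second,
there is a sparse set $A$ such that every function that is diagonally
noncomputable relative to $Z_n'$ either computes a function dominating $m$ or,
together with $m$, enumerates an infinite set disjoint from $A$. Third, we
never add an infinite set disjoint from $A$. The last point is the main one,
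and it calls for a new preservation theorem (Theorem \ref{step}). Its proof
rests on a notion of largeness for families of finite sets, which we develop in
Section \ref{large}. The preservation theorem is proved in Section \ref{one},
and the model is assembled in Section \ref{model}.

Several ideas come from earlier work. The bottom level of our notion of
largeness is a version of partition largeness, and Lemma \ref{side} is modeled
on the partition genericity of Monin and Patey \cite{MP2}. The higher levels
are an effective counterpart of the Laver property of forcing notions
\cite{La}. To obtain moduli we make our generics $\Pi^0_2$ singletons by
Friedberg-style coding. This device goes back to work of Harrington, and was
used in a related way by Binns, Shore, and Simpson \cite{BSS}.

Our method has two limitations. In Theorem \ref{step} we need the oracle $Z'$
to recognize which extensions of a condition are allowed, and this is why (1)
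concerns 2-DNR rather than DNR. Also, the property we preserve is not preserved
by WKL$_0$. So we leave the following open.

\begin{q}
Does SRT$^2_2$ have a minimal $\omega$-model? Does WKL$_0$ + RT$^2_2$?
\end{q}

\section{Large families of finite sets}\label{large}

\noindent Throughout this section we fix an order $\gamma$. A \emph{block} is a
nonempty finite subset of $\omega$, and a \emph{family} is a set of blocks. For
$c\geq1$ let
\[
g_c(n)=c\cdot\gamma(n+c).
\]
A set $S\subseteq2^\omega$ is \emph{$c$-thin} if, for every $n$, the members of
$S$ have at most $2^n$ different initial segments of length $g_c(n)$. A set is
$c$-thin if and only if all of its finite subsets are, and a $c'$-thin set is
$c$-thin whenever $c\leq c'$. A \emph{labeling} of a family $\mc F$ is a
function $\ell:\mc F\to2^\omega$. A subfamily $\mc E$ is \emph{$c$-thin under
$\ell$} if $\{\ell(E)\mid E\in\mc E\}$ is $c$-thin.

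\begin{defn}
Let $c\geq1$. A family $\mc F$ is \emph{$(c,0)$-small} if there is a coloring
of $\omega$ with $c$ colors under which no $E\in\mc F$ with $\min E\geq c$ is
monochromatic. It is \emph{$(c,d+1)$-small} if it has a labeling under which
every $c$-thin subfamily is $(c,d)$-small.

A family is \emph{$c$-small} if it is $(c,c)$-small, \emph{small} if it is
$c$-small for some $c$, and \emph{large} otherwise.
\end{defn}

\begin{lem}\label{basic}\
\begin{enumerate}
\item Every subfamily of a $(c,d)$-small family is $(c',d')$-small for all
$c'\geq c$ and $d'\geq d$.
\item A family is $(c,d)$-small if and only if all of its finite subfamilies
are. Whether a finite family is $(c,d)$-small can be decided from $\gamma$,
uniformly in $c$ and $d$.
\item The union of two small families is small.
\item For any $n$ and any finite coloring of $\omega$, the blocks that have an
element below $n$ or are not monochromatic form a small family. The family of
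all blocks is large.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Closure under subfamilies and monotonicity in $c$ follow by induction on
$d$. Then any labeling of a $(c,d)$-small family shows that it is
$(c,d+1)$-small.

(2) We use induction on $d$. For $d=0$ the first statement follows by
compactness, and the second is clear. By the inductive hypothesis, a labeling
witnesses that $\mc F$ is $(c,d+1)$-small as soon as every finite $c$-thin
subfamily is $(c,d)$-small. Whether a subfamily with at most $2^N$ members is
$c$-thin depends only on the first $g_c(N)$ bits of its labels. So the first
statement follows from the compactness of $(2^\omega)^{\mc F}$, and the second
by a finite search.

(3) We show by induction on $d$ that the union of two $(c,d)$-small families is
$(c^2,d)$-small. We may assume that the families are disjoint. For $d=0$, take
the product of the two colorings. For $d>0$, take the union of the two
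labelings. Every $c^2$-thin subfamily is $c$-thin, and so is a union of two
$(c,d-1)$-small families.

(4) The first statement is immediate. A family with one member is $c$-thin
under any labeling, so by induction on $d$, no family containing the block
$\{c\}$ is $(c,d)$-small.
\end{proof}

We will use this lemma freely. An \emph{$r$-tree} is a nonempty set $T$ of
sequences of blocks of length at most $r$, closed under initial segments, such
that $\{E\mid\nu\cat E\in T\}$ is large for every $\nu\in T$ of length less
than $r$. Its \emph{leaves} are its members of length $r$.

\begin{lem}\label{thin}
Let $T$ be an $r$-tree, let $\ell$ map the leaves of $T$ into $2^\omega$, and
let $c\geq1$. There is an $r$-tree $T'\subseteq T$ such that the image under
$\ell$ of the leaves of $T'$ is $c$-thin.
\end{lem}

\begin{proof}
First extend $\ell$ to all of $T$, working down from the leaves. If $\ell$ is
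defined on the immediate successors of $\nu$, choose $\ell(\nu)$ so that for
every $n$ the family
\[
\mc F_{\nu,n}=\{E\mid \nu\cat E\in T\ \wedge\
\ell(\nu\cat E)\uhr n=\ell(\nu)\uhr n\}
\]
is large. We can do so one bit at a time, by Lemma \ref{basic}(3).

We build finite sets $T_0\subseteq T_1\subseteq\cdots\subseteq T$, closed under
initial segments, such that each $\ell[T_s]$ is $c$-thin. Let $T_0$ consist of
the empty sequence. At step $s$ we are given a node $\nu\in T_s$ that is not a
leaf of $T$ and a number $a\geq1$, and we add a set of successors of $\nu$
whose last entries form a family that is not $a$-small. We arrange for every
pair $(\nu,a)$ that ever becomes eligible to be treated. Then
$T'=\bigcup_sT_s$ is as required.

To carry out step $s$, choose $N$ with $2^N\geq|T_s|$, and let
$b=\max(a,c+N+1)$, so that $g_b(n)\geq g_c(n+N+1)$ for all $n$. The family
$\mc F_{\nu,g_c(N+1)}$ is not $(b,b+1)$-small. Hence, under the labeling
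$E\mapsto\ell(\nu\cat E)$, it has a finite $b$-thin subfamily $\mc E$ that is
not $b$-small. Let $T_{s+1}=T_s\cup\{\nu\cat E\mid E\in\mc E\}$. For
$n\leq N+1$, the new labels contribute no new initial segments of length
$g_c(n)$, because they agree with $\ell(\nu)$ that far. For every $n$, the
number of initial segments of length $g_c(n+N+1)$ in $\ell[T_{s+1}]$ is at most
$2^N+2^n\leq2^{n+N+1}$. Thus $\ell[T_{s+1}]$ is $c$-thin.
\end{proof}

For an $r$-tree $T$, let $P(T)$ be the family of all $E_i\cup E_j$ such that
$(E_1,\ldots,E_r)$ is a leaf of $T$ and $i<j$. The next lemma is the
combinatorial heart of the paper.

\begin{lem}\label{pairs}
For all $c\geq1$ and $d$ there is an $r$ such that $P(T)$ is not $(c,d)$-small
for any $r$-tree $T$. Hence if a family contains $P(T)$ for some $r$-tree $T$
for each $r$, then it is large.
\end{lem}

\begin{proof}
Fix $c$ and proceed by induction on $d$. For $d=0$, let $r=c+1$. Given a
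coloring of $\omega$ with $c$ colors, every large family contains a
monochromatic block with least element at least $c$. So every $r$-tree $T$ has
a leaf consisting of such blocks. Two of them have the same color, and their
union belongs to $P(T)$.

Suppose that $r\geq2$ works for $d$. Choose $N$ with $2^N\geq r^2$. By the
finite Ramsey Theorem, choose $r'$ so that every coloring of the pairs from
$\{1,\ldots,r'\}$ with $2^{g_c(N)}$ colors has a homogeneous set of size $r$.
Let $T$ be an $r'$-tree and let $\ell$ be a labeling of $P(T)$. We must find a
$c$-thin subfamily that is not $(c,d)$-small.

Let $k=\binom{r'}{2}$. Assign to each leaf $(E_1,\ldots,E_{r'})$ the element of
$2^\omega$ obtained by interleaving the $k$ sequences $\ell(E_i\cup E_j)$ in a
fixed order. Let $b=\max(kc,c+N)$, so that $g_b(n)\geq k\,g_c(n+N)$. By Lemma
\ref{thin}, there is an $r'$-tree $T'\subseteq T$ on whose leaves these
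elements form a $b$-thin set. For $i<j$, let
\[
S_{ij}=\{\ell(E_i\cup E_j)\mid(E_1,\ldots,E_{r'})\text{ is a leaf of }T'\}.
\]
For every $n$, the members of $S_{ij}$ have at most $2^n$ initial segments of
length $g_c(n+N)$. In particular, they all have the same initial segment of
length $g_c(N)$. Choose $I\subseteq\{1,\ldots,r'\}$ of size $r$ so that this
string is the same for all $i<j$ in $I$, and let $S$ be the union of the
corresponding sets $S_{ij}$. Then $S$ has just one initial segment of length
$g_c(n)$ for $n\leq N$, and at most $r^22^n\leq2^{n+N}$ of length $g_c(n+N)$
for each $n$. So $S$ is $c$-thin.

Now prune $T'$ so that, for each $i\notin I$, every remaining node of length
$i-1$ has exactly one immediate successor, while all successors are kept at the
other remaining nodes. Deleting the coordinates outside $I$ then gives an
$r$-tree $T''$ such that $P(T'')\subseteq P(T)$ and $\ell[P(T'')]\subseteq S$.
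By the choice of $r$, the family $P(T'')$ is not $(c,d)$-small.
\end{proof}

\section{Adding one solution}\label{one}

\noindent In this section we prove the theorem that supplies each link of our
chain. We begin with the property to be preserved. For an order $h$ and a
finite set $V$, let
\[
w_h(V)=\sum_{x\in V}2^{-h(x)}.
\]
Finite objects are always identified with their canonical indices.

\begin{defn}
Let $h$ be a $Z$-computable order. A set $A$ is \emph{$h$-absorbing over $Z$}
if every $Z$-c.e.\ collection of finite sets on which $w_h$ takes arbitrarily
small values has a member contained in $A$.
\end{defn}

By considering singletons, we see that such an $A$ meets every infinite
$Z$-c.e.\ set.

Our absorbing sets will come from the following construction. The
\emph{weight} of a set $R\subseteq\omega\times\omega$ is
$\wt(R)=\sum_{(x,d)\in R}2^{-d}$. For an oracle $Y$, let $U^Y$ be the union of
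all finite sets $R\subseteq\omega\times\omega$ such that, for some $n$, we have
$\Phi^Y_n(n)=R$ and $\wt(R)\leq2^{-n}$. Then $U^Y$ is $Y$-c.e.\ and
$\wt(U^Y)\leq2$. Furthermore,
\begin{equation}\label{diag}
\parbox{0.85\textwidth}{if $(R_n)_{n\in\omega}$ is a $Y$-computable sequence of
finite sets with $\wt(R_n)\leq2^{-n}$, then $R_n\subseteq U^Y$ for some $n$.}
\end{equation}
Indeed, we can take $n$ to be an index of the sequence.

\begin{thm}\label{step}
Let $h$ be a $Z$-computable order, and let $h^-(x)=\lfloor h(x)/2\rfloor$. Let
$A$ be c.e.\ in $Z'$ and $h$-absorbing over $Z$, and let $B\tleq Z'$. Then
there is a $u\in\omega^\omega$, arithmetic in $Z$, with the following
properties.
\begin{enumerate}
\item[(a)] The set $H=\{x\mid u(x)\text{ is odd}\}$ is an infinite subset of
$B$ or of $\overline B$.
\item[(b)] $Z''\tleq Z'\oplus u$.
\item[(c)] There is an increasing function $m\tleq Z\oplus u$ such that
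$u\tleq Z\oplus g$ for every $g$ that dominates $m$.
\item[(d)] Let $W$ be a $(Z\oplus u)$-c.e.\ set of pairs $(V,R)$ of finite sets
$V\subseteq\omega$ and $R\subseteq\omega\times\omega$. If $w_{h^-}(V)+\wt(R)$
takes arbitrarily small values on $W$, then there is a $(V,R)\in W$ with
$V\subseteq A$ and $R\subseteq U^{Z'}$.
\end{enumerate}
\end{thm}

The clause about $V$ in (d) keeps $A$ absorbing, at the cost of halving $h$.
The clause about $R$ will let us create a new absorbing set that is sparse with
respect to $m$.

The proof occupies the rest of this section. Fix $Z$, $h$, $A$, and $B$ as in
the theorem, and write $\|V\|$ for $w_{h^-}(V)$. We use the notions of Section
\ref{large} with the $Z$-computable order
\[
\gamma(n)=\min\{x\mid h^-(x)\geq2n\}.
\]

\subsection{The forcing}

For a set $\mf C$ of pairs $(E,V)$, where $E$ is a block and $V$ is a finite
set, let $\dom\mf C$ be the family of its first coordinates, and let
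\begin{align*}
\mf C[k]&=\{E\mid\exists V\,((E,V)\in\mf C\ \wedge\ \|V\|\leq2^{-k})\},\\
\mf C^A&=\{E\mid\exists V\,((E,V)\in\mf C\ \wedge\ V\subseteq A)\}.
\end{align*}

\begin{defn}
Such a set $\mf C$ is a \emph{context} if it is $Z$-c.e., every $\mf C[k]$ is
large, and $(E',V)\in\mf C$ whenever $(E,V)\in\mf C$ and $E'\supseteq E$ is a
block. A context $\mf D$ \emph{refines} $\mf C$ if for each $(E,V)\in\mf D$
there is a $V'\subseteq V$ with $(E,V')\in\mf C$.
\end{defn}

Refinement is transitive, and if $\mf D$ refines $\mf C$ then
$\mf D^A\subseteq\mf C^A$. The following lemma is the only place where we use
the hypothesis that $A$ is absorbing.

\begin{lem}\label{good}
If $\mf C$ is a context, then $\mf C^A$ is large.
\end{lem}

\begin{proof}
Fix $c\geq1$. Let $\mc V$ be the collection of all sets $V_1\cup\cdots\cup V_s$
such that there are $(E_1,V_1),\ldots,(E_s,V_s)\in\mf C$ for which
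$\{E_1,\ldots,E_s\}$ is not $c$-small. This collection is $Z$-c.e., and if one
of its members is contained in $A$, then $\mf C^A$ is not $c$-small. So it is
enough to show that $w_h$ takes arbitrarily small values on $\mc V$.

Given $k$, choose for each $E\in\mf C[k]$ a set $V_E$ with $(E,V_E)\in\mf C$
and $\|V_E\|\leq2^{-k}$, and label $E$ with the characteristic function of
$V_E$. Since $\mf C[k]$ is not $(c,c+1)$-small, it has a finite $c$-thin
subfamily $\mc E$ that is not $c$-small. Then $V=\bigcup_{E\in\mc E}V_E$ is in
$\mc V$.

The sets $V_E$ for $E\in\mc E$ all agree below $g_c(0)$, so that part of $V$
contributes at most $2^{-k}$ to $w_h(V)$. They have at most $2^{n+1}$ different
intersections with the interval $[g_c(n),g_c(n+1))$. For $x$ in this interval
we have $h^-(x)\geq2(n+c)$, and hence $2^{-h(x)}\leq4^{-n-c}\,2^{-h^-(x)}$.
Therefore
\[
w_h(V)\leq2^{-k}\Bigl(1+\sum_{n}2^{n+1}4^{-n-c}\Bigr)\leq2^{1-k}.\qedhere
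\]
\end{proof}

We can now choose between $B$ and $\overline B$ once and for all.

\begin{lem}\label{side}
There are an $X\in\{B,\overline B\}$ and a context $\mf C_*$ such that, for
every context $\mf D$ refining $\mf C_*$, the family
$\{E\in\mf D^A\mid E\subseteq X\}$ is large.
\end{lem}

\begin{proof}
The set of all pairs $(E,\emptyset)$ is a context, and every context refines
it. If this context and $X=B$ do not satisfy the lemma, then there is a context
$\mf C_*$ such that $\{E\in\mf C_*^A\mid E\subseteq B\}$ is small. Let $\mf D$
refine $\mf C_*$. The family $\mf D^A\subseteq\mf C_*^A$ is large by Lemma
\ref{good}. Its members that are contained in $B$ form a small family, as do
those that meet both $B$ and $\overline B$. Hence those contained in
$\overline B$ form a large family.
\end{proof}

Fix such $X$ and $\mf C_*$. A \emph{constraint} is a $Z$-c.e.\ collection
$\mc Q$ of finite sets that is closed under finite supersets. We think of its
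members as being forbidden to occur as subsets of $H$.

\begin{defn}
Let $\mf C$ be a context and $\mc Q$ a constraint. A finite set $F$ is
\emph{safe for $(\mf C,\mc Q)$} if $\{E\in\mf C[k]\mid F\cup E\in\mc Q\}$ is
small for some $k$.
\end{defn}

Thus $F$ is unsafe exactly when $\{(E,V)\in\mf C\mid F\cup E\in\mc Q\}$ is a
context. The following facts are immediate from the definition and Lemma
\ref{basic}. A safe set is not in $\mc Q$, and its subsets are safe. It remains
safe if $\mf C$ is replaced by a context contained in $\mf C$. A set that is
safe for $(\mf C,\mc Q_0)$ and for $(\mf C,\mc Q_1)$ is safe for
$(\mf C,\mc Q_0\cup\mc Q_1)$. Finally, being $c$-small is a $\Pi^0_1(Z)$
property of a $Z$-c.e.\ family, so the safe sets for $(\mf C,\mc Q)$ form a
collection that is c.e.\ in $Z'$.

The next lemma says that, after we shrink the context, most extensions of a
safe set are safe.

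\begin{lem}\label{core}
If $F$ is safe for $(\mf C,\mc Q)$, then there is a context
$\mf D\subseteq\mf C$ such that the family
\[
\mc N(\mf D)=\{E\in\dom\mf D\mid F\cup E\text{ is not safe for }(\mf D,\mc Q)\}
\]
is small.
\end{lem}

\begin{proof}
Let $k$ witness that $F$ is safe. By discarding the pairs $(E,V)$ with
$\|V\|>2^{-k}$, we may assume that
\[
\mc F=\{E\in\dom\mf C\mid F\cup E\in\mc Q\}
\]
is small. Suppose that $\mc N(\mf D)$ is large for every context
$\mf D\subseteq\mf C$. Given $r$, we define an $r$-tree $T$, together with a
context $\mf C_\nu\subseteq\mf C$ for each $\nu\in T$. The context at the root
is $\mf C$. If $\nu\in T$ has length less than $r$, then its immediate
successors are the sequences $\nu\cat E$ with $E\in\mc N(\mf C_\nu)$, and
\[
\mf C_{\nu\cat E}=\{(E',V)\in\mf C_\nu\mid F\cup E\cup E'\in\mc Q\}.
\]
This set is a context because $F\cup E$ is not safe for $(\mf C_\nu,\mc Q)$.

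Let $(E_1,\ldots,E_r)$ be a leaf of $T$ and let $i<j$. The contexts decrease
along the leaf, so $E_j\in\dom\mf C_{(E_1,\ldots,E_i)}$. Hence
$F\cup E_i\cup E_j\in\mc Q$. Also $E_i\cup E_j\in\dom\mf C$, since $\dom\mf C$
is closed under finite supersets. Thus $P(T)\subseteq\mc F$. As $r$ was
arbitrary, Lemma \ref{pairs} shows that $\mc F$ is large, which is a
contradiction.
\end{proof}

For $\tau\in\omega^{<\omega}$, let $H_\tau=\{x<|\tau|\mid\tau(x)\text{ is
odd}\}$. A \emph{condition} is a triple $(\tau,\mf C,\mc Q)$ such that $\mf C$
is a context refining $\mf C_*$, $\mc Q$ is a constraint, and $H_\tau$ is a
subset of $X$ that is safe for $(\mf C,\mc Q)$. Appending even numbers to
$\tau$ does not change $H_\tau$, so we can use even entries for coding.

\subsection{The construction}

For $\rho\in\omega^{<\omega}$, let $W_e^{Z\oplus\rho}$ be the set of pairs
$(V,R)$ enumerated by the $e$th oracle machine with oracle $Z\oplus\rho$,
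without any query beyond the end of $\rho$. Stage $e$ of the construction will
ensure (d) for $W_e^{Z\oplus u}$. To obtain (b) and (c), we need $Z'$ to be
able to tell from $u$ where each stage ends. For this reason each stage begins
by recording in $u$ a description of the search it is about to make.

Fix a computable bijective coding $\langle k,e,i\rangle$ of the triples with
$k\geq1$. Let $\xi$ be a string whose last entry is $2\langle k,e,i\rangle$,
and let $\mf C$ be the $i$th $Z$-c.e.\ set of pairs $(E,V)$. A \emph{candidate
for $\xi$} is a tuple $(E,V_0,V_1,R,\rho)$ such that
\begin{itemize}
\item $(E,V_0)\in\mf C$;
\item $\rho\succeq\xi$ and $H_\rho\subseteq H_\xi\cup E$;
\item $(V_1,R)\in W_e^{Z\oplus\rho}$; and
\item each of $\|V_0\|$, $\|V_1\|$, and $\wt(R)$ is at most $2^{-k}$.
\end{itemize}
We call $E$ the \emph{block} of the candidate. The candidates for $\xi$ are
uniformly $Z$-c.e. Search $Z$-computably for a finite set of them whose blocks
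form a family that is not $k$-small. If the search succeeds, let $\mc S_\xi$ be
the first such set found, and let $L(\xi)$ be the greatest length of a string
$\rho$ occurring in it. If it fails, let $L(\xi)=|\xi|$. Also let
$L(\xi)=|\xi|$ for strings that do not end in an even number. Then $L$ is a
total $Z'$-computable function with $L(\xi)\geq|\xi|$.

The construction has as a parameter a function $b\in\omega^\omega$, which we
specify later. Begin with the condition consisting of the empty string,
$\mf C_*$, and the empty constraint.

At stage $e$ we are given a condition $(\tau,\mf C,\mc Q)$. By Lemma
\ref{core}, we can shrink $\mf C$ so that
\[
\mc N=\{E\in\dom\mf C\mid H_\tau\cup E\text{ is not safe for }(\mf C,\mc Q)\}
\]
is small. Let $i$ be an index of this context, and for $k\geq1$ let
$\xi_k=\tau\cat2\langle k,e,i\rangle$. We define a string $\eta$ and a
constraint $\mc Q'$ by cases.

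\smallskip
\emph{Case 1.} The search for $\xi_k$ fails for some $k$. Fix such a $k$. Let
$\mc Q_k$ be the constraint consisting of the finite sets that contain $H_\rho$
for some $\rho\succeq\xi_k$ such that $W_e^{Z\oplus\rho}$ has a member $(V,R)$
with $\|V\|\leq2^{-k}$ and $\wt(R)\leq2^{-k}$. The family of blocks of
candidates for $\xi_k$ is exactly $\{E\in\mf C[k]\mid H_\tau\cup
E\in\mc Q_k\}$. Since the search fails, this family is $k$-small, so $H_\tau$
is safe for $(\mf C,\mc Q_k)$. Let $\eta=\xi_k$ and $\mc Q'=\mc Q\cup\mc Q_k$.

\smallskip
\emph{Case 2.} The search for $\xi_k$ succeeds for every $k$. Call a candidate
$(E,V_0,V_1,R,\rho)$ \emph{acceptable} if $V_0\cup V_1\subseteq A$,
$E\subseteq X$, and $H_\tau\cup E$ is safe for $(\mf C,\mc Q)$.

We claim that for each $n$ there is an acceptable candidate in some
$\mc S_{\xi_k}$ with $k>n$. Let $\mf D$ be the set of all pairs
$(E',V_0\cup V_1)$ such that $E'\supseteq E$ is a block and
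$(E,V_0,V_1,R,\rho)\in\mc S_{\xi_k}$ for some $k>n$. For $k>\max(n,j)$, the
family $\mf D[j]$ contains all the blocks of $\mc S_{\xi_k}$, and so is not
$k$-small. Thus $\mf D$ is a context. It refines $\mf C$, and hence $\mf C_*$.
By Lemma \ref{side} and the smallness of $\mc N$, there is an $E'\in\mf D^A$
with $E'\subseteq X$ and $E'\notin\mc N$. Since $E'\in\dom\mf C$, the set
$H_\tau\cup E'$ is safe. A candidate witnessing that $E'\in\mf D^A$ has its
block contained in $E'$, and is therefore acceptable. This proves the claim.

Acceptability is a $Z'$-c.e.\ property. So given $n$, the oracle $Z'$ can find
a candidate as in the claim, and the component $R$ of this candidate has weight
at most $2^{-n}$. By \eqref{diag}, there are a $k$ and an acceptable
$(E,V_0,V_1,R,\rho)\in\mc S_{\xi_k}$ with $R\subseteq U^{Z'}$. Fix these, let
$\eta$ be the result of padding $\rho$ with zeros to length $L(\xi_k)$, and let
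$\mc Q'=\mc Q$.

\smallskip
In both cases $(\eta,\mf C,\mc Q')$ is a condition, $\eta\succeq\xi_k$, and
$|\eta|=L(\xi_k)$. We pass the condition $(\eta\cat2b(e),\mf C,\mc Q')$ on to
stage $e+1$. Let $u$ be the union of the strings of all these conditions.

It remains to choose $b$. Represent contexts and constraints by their indices,
and make each choice above by taking the least witness. By Lemma
\ref{basic}(2), the case distinction and all of these choices are governed by
finitely many relations that are arithmetic in $Z$ and do not depend on $b$.
Hence there is a $t\geq2$, independent of $b$, such that
$u\tleq Z^{(t)}\oplus b$. It is well known that there is a $\Pi^0_1(Z)$ class
$\mc B\subseteq\omega^\omega$ with exactly one member, whose join with $Z$ has
the degree of $Z^{(t)}$ (see \cite{JM} or \cite[Section II.4]{Sa}). Let $b$ be
this member. Then $u$ is arithmetic in $Z$, and $u=\Theta^{Z\oplus b}$ for some
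Turing functional $\Theta$.

\subsection{The verification}

We begin with (d). Suppose that $\|V\|+\wt(R)$ takes arbitrarily small values
on $W_e^{Z\oplus u}$. If Case 1 held at stage $e$, with witness $k$, then some
initial segment $\rho$ of $u$ would have $H_\rho\in\mc Q_k$. Every sufficiently
late condition $(\tau,\mf C,\mc Q)$ would then have $H_\tau\in\mc Q$,
contradicting the safety of $H_\tau$. So Case 2 holds, and the pair $(V_1,R)$
chosen there is as required.

For (a), we have $H\subseteq X$ by the definition of a condition. Given $n$,
let $e$ be such that $W_e^{Z\oplus\rho}=\{(\emptyset,\emptyset)\}$ if $H_\rho$
has an element greater than $n$, and $W_e^{Z\oplus\rho}=\emptyset$ otherwise.
At stage $e$, every $E\in\mf C[k]$ with $\min E>\max(n,|\xi_k|)$ is the block
of a candidate for $\xi_k$. These blocks form a large family, so the search
succeeds for every $k$. Thus Case 2 holds, and $H$ has an element greater than
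$n$.

For (b), given any $v\in\omega^\omega$, let
\[
l_0=0,\qquad l_{e+1}=L(v\uhr(l_e+1))+1,\qquad
D(v)(e)=\lfloor v(l_{e+1}-1)/2\rfloor.
\]
Then $D$ is a total $Z'$-computable functional on $\omega^\omega$. When $v=u$,
the number $l_e$ is the length of the string with which stage $e$ begins, so
$D(u)=b$. Hence $Z''\tleq Z\oplus b\tleq Z'\oplus u$.

For (c), consider the class of all $v$ such that $D(v)\in\mc B$ and
$\Theta^{Z\oplus D(v)}(n)=v(n)$ whenever the left side converges. This class is
$\Pi^0_1(Z')$ and contains $u$. If $v$ belongs to it, then $D(v)=b$, so $v=u$.
Thus there is a $Z'$-computable tree $T\subseteq\omega^{<\omega}$ whose only
path is $u$. Let $(T_s)_{s\in\omega}$ be a $Z$-computable approximation to $T$.
Let $m(n)$ be the least $s$ that is greater than $n$, $u(n)$, and all earlier
values of $m$, and is such that $u\uhr j\in T_s$ for all $j\leq n$. Then $m$ is
increasing and $m\tleq Z\oplus u$.

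Suppose that $g$ dominates $m$. After a finite change, we may assume that
$g(n)\geq m(n)$ for all $n$. Let $\mc P$ be the class of all $v$ such that, for
every $n$,
\[
v(n)\leq g(n)\quad\text{and}\quad
\exists s\in(n,g(n)]\ \forall j\leq n\ (v\uhr j\in T_s).
\]
Then $u\in\mc P$. Each initial segment of a member of $\mc P$ is in $T_s$ for
infinitely many $s$, and hence is in $T$. So $\mc P=\{u\}$. Since $\mc P$ is a
$\Pi^0_1(Z\oplus g)$ class bounded by $g$, we have $u\tleq Z\oplus g$. This
completes the proof of Theorem \ref{step}.

\section{RT$^2_2$ has a minimal $\omega$-model}\label{model}

\noindent We need two facts about diagonally noncomputable functions. The first
is a consequence of Miller's result mentioned in the introduction. For
completeness we include a proof, which combines the coloring of Jockusch
\cite[Theorem 3.1]{J} with the argument of \cite[Theorem 2.3]{HJKLS}.

\begin{lem}\label{twodnr}
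Every $\omega$-model of RT$^2_2$ satisfies 2-DNR.
\end{lem}

\begin{proof}
Fix a set $Y$. Let $F_e$ be the finite set $\Phi_e^{Y'}(e)$, provided that this
computation converges and the set has exactly $2e+2$ elements. Let $F_{e,s}$ be
the usual $Y$-computable approximation, so that if $F_e$ is defined then
$F_{e,s}=F_e$ for almost all $s$. We color the pairs $\{x,s\}$ with $x<s$ as
follows. For $e=0,\ldots,s-1$ in turn, if $F_{e,s}$ is a subset of $[0,s)$ of
size $2e+2$, pick two of its elements that have not yet been picked for $s$,
and give their pairs with $s$ different colors. Give the remaining pairs color
$0$. This coloring is $Y$-computable, and no infinite homogeneous set $H$
contains any $F_e$. So the function taking $e$ to the set of the first $2e+2$
elements of $H$ is diagonally noncomputable relative to $Y'$.
\end{proof}

For an increasing function $m$ and an oracle $Y$, let
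\[
h_m(x)=\min\{d\mid m(d)\geq x\}\qquad\text{and}\qquad
A^Y_m=\{x\mid(x,h_m(x))\in U^Y\}.
\]
Note that $h_m$ is an $m$-computable order.

\begin{lem}\label{dom}
Let $p$ be diagonally noncomputable relative to $Y$. There is a function $q$,
computable from $p$, with the following properties.
\begin{enumerate}
\item For each increasing $m$, either $q$ dominates $m$ or there is an infinite
$(p\oplus m)$-c.e.\ set disjoint from $A^Y_m$.
\item If $q$ dominates every computable function, then so does
$p^*(n)=\max_{e\leq n}p(e)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $G_d$ be the set of all $x$ such that $x<d$ or $(x,d')\in U^Y$ for some
$d'\leq d$. These sets are uniformly $Y$-c.e., and $G_d$ has at most
$n_d=d+2^{d+1}$ elements. We use a standard method to pick a number outside
$G_d$. Identify $\omega$ with $\omega^{n_d}$, computably in $d$. For
$1\leq j\leq n_d$, compute an index $e(d,j)$ such that
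$\Phi^Y_{e(d,j)}(e(d,j))$ is the $j$th coordinate of the $j$th number
enumerated into $G_d$, if there is one. Let
\[
q(d)=\bigl(p(e(d,1)),\ldots,p(e(d,n_d))\bigr).
\]
Then $q(d)\notin G_d$.

If $q(d)\leq m(d)$, then $h_m(q(d))\leq d$, so $q(d)\notin A^Y_m$. Since
$q(d)\geq d$, the set $\{q(d)\mid q(d)\leq m(d)\}$ is infinite unless $q$
dominates $m$. This proves (1).

For (2), there are an increasing computable function $t$ and a computable
function $f$, nondecreasing in its second argument, such that
$q(d)\leq f(d,p^*(t(d)))$ for all $d$. Suppose that $\varphi$ is computable and
nondecreasing, and that $p^*(n)\leq\varphi(n)$ for infinitely many $n$. For
each such $n\geq t(0)$, let $d$ satisfy $t(d)\leq n<t(d+1)$. Then
$q(d)\leq f(d,\varphi(t(d+1)))$. So $q$ fails to dominate some computable
function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Robinson's Jump Interpolation Theorem (see \cite[Section VIII.4]{So}), there
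is a high incomplete c.e.\ set $Z_0$ that computes $C$. Since $Z_0$ is high, it
computes a function that dominates every computable function. Since it is c.e.,
it computes its own settling time function. So there is an increasing
$m_0\tleq Z_0$ that dominates every computable function and is such that every
function dominating $m_0$ computes $Z_0$.

We define arithmetic sets $Z_0\tleq Z_1\tleq\cdots$, orders $h_n\tleq Z_n$, and
sets $A_0\supseteq A_1\supseteq\cdots$ so that $A_n$ is c.e.\ in $Z_n'$ and is
$h_n$-absorbing over $Z_n$.

Let $h_0=h_{m_0}$ and $A_0=A^\emptyset_{m_0}$. To see that $A_0$ is
$h_0$-absorbing over $Z_0$, take a $Z_0$-c.e.\ collection of finite sets on
which $w_{h_0}$ takes arbitrarily small values. Then $Z_0$ computes a sequence
of members $V_n$ with $w_{h_0}(V_n)\leq2^{-n}$. Let
$R_n=\{(x,h_0(x))\mid x\in V_n\}$. By Arslanov's Completeness Criterion (see
\cite[Section V.5]{So}), $Z_0$ computes no diagonally noncomputable function,
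so $\Phi_n(n)=R_n$ for some $n$. Then $R_n\subseteq U^\emptyset$, and hence
$V_n\subseteq A_0$.

Given $Z_n$, $h_n$, and $A_n$, choose a set $B_n\tleq Z_n'$. We make these
choices so that every set computable from some $Z_j'$ is eventually chosen.
Apply Theorem \ref{step} to $Z_n$, $h_n$, $A_n$, and $B_n$ to obtain $u$, and
let $m_{n+1}$ be the function in part (c) of that theorem. Let
\[
Z_{n+1}=Z_n\oplus u,\qquad h_{n+1}=\min(h_n^-,h_{m_{n+1}}),\qquad
A_{n+1}=A_n\cap A^{Z_n'}_{m_{n+1}}.
\]
Then $h_{n+1}$ is a $Z_{n+1}$-computable order and $A_{n+1}$ is c.e.\ in
$Z_{n+1}'$. Suppose that $w_{h_{n+1}}$ takes arbitrarily small values on a
$Z_{n+1}$-c.e.\ collection $\mc V$ of finite sets. Apply part (d) to the pairs
$(V,R_V)$ with $V\in\mc V$, where $R_V=\{(x,h_{m_{n+1}}(x))\mid x\in V\}$. We
can do so because $w_{h_n^-}(V)+\wt(R_V)\leq2w_{h_{n+1}}(V)$. We obtain a
$V\in\mc V$ with $V\subseteq A_n$ and $R_V\subseteq U^{Z_n'}$, which means that
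$V\subseteq A_{n+1}$. So $A_{n+1}$ is $h_{n+1}$-absorbing over $Z_{n+1}$.

Let $\mc M$ be the Turing ideal generated by the sets $Z_n$. By part (a) and
the choice of the $B_n$, every set that is $\Delta^0_2$ relative to a member of
$\mc M$ contains or is disjoint from an infinite member of $\mc M$. Thus
$\mc M$ satisfies SRT$^2_2$ \cite[Lemma 2.2]{HJKLS}. By part (b), we have
$Z_n''\tleq Z_{n+1}'$. By the relativized form of a theorem of Jockusch and
Stephan \cite[Theorem 2.1]{JS}, it follows that $Z_{n+1}$ computes a cohesive
set for each uniformly $Z_n$-computable sequence of sets. So $\mc M$ satisfies
COH, and hence RT$^2_2$.

An infinite set that is c.e.\ in a member of $\mc M$ is c.e.\ in $Z_j$ for all
sufficiently large $j$, and so meets $A_j$ for all such $j$. Since the $A_j$
decrease,
\begin{equation}\label{meet}
\parbox{0.85\textwidth}{every infinite set that is c.e.\ in a member of $\mc M$
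meets every $A_n$.}
\end{equation}

We can now verify the four properties. Let $p\in\mc M$ be diagonally
noncomputable, and let $q$ be given by Lemma \ref{dom} with $Y=\emptyset$. By
\eqref{meet}, $q$ dominates $m_0$. Hence $p$ computes $Z_0$, which gives (2).
Also, $q$ dominates every computable function, which gives (3).

For (1), let $\mc M'\subseteq\mc M$ be an $\omega$-model of 2-DNR. We show by
induction that $Z_n\in\mc M'$ for all $n$. A function that is diagonally
noncomputable relative to $\emptyset'$ computes a diagonally noncomputable
function, so $Z_0\in\mc M'$ by the previous paragraph. Suppose that
$Z_n\in\mc M'$. Then there is a $p\in\mc M'$ that is diagonally noncomputable
relative to $Z_n'$. Let $q$ be given by Lemma \ref{dom} with $Y=Z_n'$. We have
$p\oplus m_{n+1}\in\mc M$ and $A_{n+1}\subseteq A^{Z_n'}_{m_{n+1}}$, so
\eqref{meet} implies that $q$ dominates $m_{n+1}$. By the choice of $m_{n+1}$,
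we have $Z_{n+1}\tleq Z_n\oplus q$, and hence $Z_{n+1}\in\mc M'$. Thus
$\mc M'=\mc M$. By Lemma \ref{twodnr}, $\mc M$ is a minimal $\omega$-model of
RT$^2_2$.

For (4), the set $U^\emptyset$ is c.e.\ and has weight at most $2$. By the
Kraft--Chaitin Theorem (see \cite[Section 3.6]{DH}), there is a constant $c$
such that $K(x)\leq h_0(x)+c$ for all $x\in A_0$. Let $h$ be a computable
order. Since $m_0$ dominates the computable function
$d\mapsto\min\{x\mid h(x)>d+1+c\}$, we have $h_0(x)+c<h(x)$ for almost all $x$.
By \eqref{meet}, every infinite set in $\mc M$ contains infinitely many
elements of $A_0$, and almost all of these satisfy $K(x)<h(x)$.
\end{proof}

We end with two consequences. The first contrasts with Seetapun's theorem, and
with its $\Delta^0_2$ form in \cite[Theorem 4.5]{HJKLS}.

\begin{cor}\label{seetapun}
There is a computable stable coloring $f$ with the following property. For
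every incomplete c.e.\ set $C$, there is an $\omega$-model of RT$^2_2$ in which
every infinite homogeneous set for $f$ computes $C$.
\end{cor}

\begin{proof}
By \cite[Lemma 2.1 and the proof of Theorem 2.3]{HJKLS}, there is a computable
stable coloring each of whose infinite homogeneous sets computes a diagonally
noncomputable function. Apply Theorem \ref{main}(2).
\end{proof}

The second shows that, although RT$^2_2$ provides an infinite subset of one
side of every $\Delta^0_2$ partition, it need not provide one for the side that
contains almost all numbers.

\begin{cor}
There is a co-c.e.\ set of asymptotic density $1$ that has no infinite subset
in some $\omega$-model of RT$^2_2$.
\end{cor}

\begin{proof}
Let $h(x)=\lfloor\frac12\log_2(x+1)\rfloor$. The set $\{x\mid K(x)\geq h(x)\}$
is co-c.e., and it omits fewer than $2^{h(n)}\leq\sqrt{n+1}$ numbers below $n$.
Apply Theorem \ref{main}(4).
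\end{proof}

\end{document}
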